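\documentclass{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\let\ov\overline
\let\wt\widetilde
\def\CC{\mathbf{C}}
\def\QQ{\mathbf{Q}}
\def\RR{\mathbf{R}}
\def\ZZ{\mathbf{Z}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cX{\mathcal{X}}
\def\gm{\mathfrak{m}}
\def\gn{\mathfrak{n}}
\def\gp{\mathfrak{p}}
\def\gk{\mathfrak{k}}
\def\gs{\mathfrak{s}}
\def\Db{\mathfrak{Db}}
\def\Dbmz{\Db^{\mathrm{mod}\,Z}}
\newcommand{\cHom}{\mathop{\mathcal{H}om}\nolimits}
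\newcommand{\cExt}{\mathop{\mathcal{E}xt}\nolimits}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title{Hermitian duality along holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a meromorphic connection which is flat along a singular holomorphic foliation has no higher cohomology with values in distributions of moderate growth. Nothing is assumed about the leaves or the irregularity. This extends the vanishing theorem behind Hermitian duality, due to Kashiwara, Sabbah and Mochizuki in the holonomic case, to a class of non-holonomic $\mathcal{D}$-modules.
\end{abstract}
\maketitle

\section*{Introduction}
M.~Kashiwara proved in \cite{Kashiwara86} that the sheaves $\cExt^q_{\cD_X}(\cM,\Db_X)$ vanish for $q>0$ when $\cM$ is a regular holonomic $\cD_X$-module and $\Db_X$ is the sheaf of distributions. This is what makes the Hermitian duality functor $\cHom_{\cD_X}(\,\cdot\,,\Db_X)$ exact. He conjectured that regularity is superfluous. The conjecture was proved in dimension one by C.~Sabbah \cite{Sabbah00}. The general case (see \cite{Mochizuki11a} and \cite[Chap.~12]{Sabbah13}) rests on the resolution of turning points of K.~Kedlaya and T.~Mochizuki \cite{Kedlaya,Mochizuki11b} and on the Stokes structure of the local system of flat sections.

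These proofs leave open whether holonomicity is needed for the vanishing. We settle this question, for distributions of moderate growth, in the case of meromorphic connections which are flat only along a singular foliation (Theorem \ref{th:main} and Corollary \ref{cor:ext}). We also show that such a system has enough solutions to make the duality pairing nondegenerate. The leaves may be dense and the singularities irregular, and no Diophantine condition appears. The question for an arbitrary coherent $\cD_X$-module is not settled here.

The proof uses neither good formal structures nor Stokes data, so it is also a new proof for ordinary flat connections. Its main step is algebraic: after a finite extension, any such connection is spanned by finitely many sections, each of which is an approximate eigenvector at every valuation (Theorem \ref{th:frame}). These sections give a Hermitian metric of moderate growth to which $L^2$ methods apply.

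\section{Foliated connections and tempered distributions}

\subsection{Notation}\label{subsec:notation}
We treat two situations at the same time.
\begin{enumerate}
\item[(a)] $U$ is a smooth connected affine variety of dimension $n$, $B=\CC$, and $R$ is the ring of regular functions on $U$.
\item[(b)] $B$ is the ring of functions holomorphic near the closed unit ball of $\CC^n$, $R=B[1/g]$ for some nonzero $g\in B$, and $U=\{|z|<1,\ g\neq0\}$.
\end{enumerate}
The ring $B$ is Noetherian \cite{Frisch67} and has finite Krull dimension. Write $R=B[x_1,\dots,x_\nu]$. Put $\rho=2+\sum|x_i|^2$ in case (a), and multiply this by $(1-|z|^2)^{-1}$ in case (b). Then $\rho\geq2$ is proper on $U$ and $\log\rho$ is plurisubharmonic.

Let $\cT$ be the $R$-module of vector fields, which in case (b) is $\bigoplus R\,\partial/\partial z_a$. Let $\cS(U)$ be the space of $C^\infty$ functions all of whose iterated derivatives along $\cT$ and $\ov\cT$ are $O(\rho^{-m})$ for every $m$. Let $\cS'(U)$ be the corresponding space of tempered distributions.

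A \emph{foliation} is a direct summand $\cF\subset\cT$ which is closed under brackets. We denote its rank by $p$ and put $\Omega=\cF^\vee$. A \emph{foliated connection} is a finitely generated projective $R$-module $E$ with a map $\nabla:E\to\Omega\otimes E$ satisfying the Leibniz rule and $\nabla^2=0$. It defines a complex
\begin{equation}\label{eq:complex}
\cS'(U)\otimes_RE\xrightarrow{\ \nabla\ }\cS'(U)\otimes_R\Omega\otimes_RE\xrightarrow{\ \nabla\ }\cdots\xrightarrow{\ \nabla\ }\cS'(U)\otimes_R\textstyle\bigwedge^p\Omega\otimes_RE.
\end{equation}
Only holomorphic vector fields occur in $\nabla$, so this complex is $\ov R$-linear.

\subsection{The vanishing theorem}

\begin{theorem}\label{th:main}
For every foliated connection, the complex \eqref{eq:complex} is exact in all degrees $q>0$.
\end{theorem}

Here is the translation into $\cD$-modules. Let $Z$ be a hypersurface in a complex manifold $X$, and let $\Dbmz_X=\cO_X(*Z)\otimes_{\cO_X}\Db_X$. Let $\cF$ be an involutive coherent $\cO_X(*Z)$-module of meromorphic vector fields which is a subbundle outside $Z$. Let $\cE$ be a coherent $\cO_X(*Z)$-module, locally free outside $Z$, with a flat connection along $\cF$. Denote by $\cD_\cF$ the ring generated by $\cO_X(*Z)$ and $\cF$, and put
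\[
\cM=\cD_X(*Z)\otimes_{\cD_\cF}\cE^\vee.
\]
Outside $Z$, the characteristic variety of $\cM$ is the conormal bundle of the foliation, which has dimension $2\dim X-p$.

\begin{corollary}\label{cor:ext}
We have $\cExt^q_{\cD_X}(\cM,\Dbmz_X)=0$ for all $q>0$.
\end{corollary}

\begin{proof}
These sheaves can be computed over $\cD_X(*Z)$. By the Spencer resolution of $\cM$, they are the cohomology sheaves of $\Dbmz_X\otimes\bigwedge^\bullet\cF^\vee\otimes\cE$. A closed germ is defined near a small closed ball. The sections of $\cF$ and $\cE$ on that ball put us in case (b), and the germ restricts to a closed element of \eqref{eq:complex}. A tempered primitive on $U$ has moderate growth along $Z$.
\end{proof}

\subsection{Reduction to commuting operators}\label{subsec:reduction}
Let $0\neq f\in R$, let $U_f=\{f\neq0\}$, and let $u\in\cS'(U_f)$. Let $\zeta$ be a smooth function on $[0,\infty)$ equal to $0$ near $0$ and to $1$ near $\infty$. Since $u$ has finite order and finite growth, $\zeta(|f|/\delta)\ov f{}^Mu$ converges in $\cS'(U)$ as $\delta\to0$, provided $M$ is large. For large $M$ this extension commutes with $\nabla$, and it equals $\ov f{}^Mu$ if $u$ comes from $\cS'(U)$.

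Thus, if Theorem \ref{th:main} holds on $U_f$, every class of positive degree on $U$ is killed by a power of $\ov f$. The theorem is therefore local on $\operatorname{Spec}R$, and we may make the following assumptions.
\begin{itemize}
\item There are $z_1,\dots,z_n\in R$ and a basis $\partial_1,\dots,\partial_n$ of $\cT$ dual to $dz_1,\dots,dz_n$.
\item $\cF$ has a basis $v_1,\dots,v_p$ with $v_i(z_j)=\delta_{ij}$ for $j\leq p$. These fields commute.
\item $E=R^r$, and $\nabla$ is given by commuting operators $\nabla_i=v_i+A_i$.
\end{itemize}
We use the Lebesgue measure of the coordinates $z$, and $\partial^\gamma$ denotes a mixed derivative in $z$ and $\ov z$. A smooth function is \emph{moderate} if each of its derivatives is bounded by a power of $\rho$. The function $\rho$ is moderate and proper. Hence, for $m$ large, each point $x\in U$ is the centre of a coordinate ball of radius $\rho(x)^{-m}$ on which $\rho$ varies at most by a factor $2$. For $m$ large, the Levi form of $\log\rho$ is at least $\rho^{-m}|dz|^2$.

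\section{Connections over a valued field}

\subsection{Foliated algebras}
For a $B$-algebra $S$, let $\Omega^1_S$ be the module of K\"ahler differentials of $S$ over $\CC$, divided in case (b) by the relations $db=\sum(\partial b/\partial z_a)\,dz_a$ for $b\in B$. Its exterior algebra carries a differential $d$. If $S$ is of finite type over $B$, then $\Omega^1_S$ is finitely generated.

We call $S$ \emph{foliated} if it is given a submodule $I\subset\Omega^1_S$ with $dI\subset I\wedge\Omega^1_S$, and we then put $\Omega_S=\Omega^1_S/I$. In \S\ref{subsec:notation}, $I$ is the annihilator of $\cF$. Any $S$-algebra $S'$ is foliated by the submodule which $I$ generates. The module $\Omega_{S'}$ is functorial in $S'$ and commutes with filtered colimits. For an ideal $\gp$, the kernel of $\Omega_S\to\Omega_{S/\gp}$ is $\gp\Omega_S+S\,d\gp$.

A \emph{flat connection} over $S$ is an operator $\nabla=d+A$ on $S^r$, where $A\in M_r(\Omega_S)$ and $dA+A\wedge A=0$.

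\subsection{Review on spherically complete fields}\label{subsec:L}
Let $L$ be an algebraically closed, spherically complete non-Archimedean field with $|L^\times|=\RR_{>0}$. Denote its valuation ring, maximal ideal and residue field by $\cO$, $\gm$ and $k$. We use two classical facts (see \cite{vanRooij}). A finite-dimensional normed $L$-vector space has an orthonormal basis, which can be chosen to extend a given orthonormal basis of a subspace. A bounded linear form on a subspace of a normed space extends with the same norm.

Assume that $L$ is a foliated $B$-algebra with $|B|\leq1$. For $\omega\in\Omega_L$ put
\[
\|\omega\|=\inf\Bigl\{\max|a_i|\Bigm|\omega=\sum a_i\,d\log f_i\Bigr\}.
\]
This is a seminorm, and $\|df\|\leq|f|$. We have
\begin{equation}\label{eq:small}
\|\omega\|<1\iff\omega\in\gm\,d\gm .
\end{equation}
Indeed, consider $a\,d\log f$ with $|a|<1$. Writing $f$ as a quotient, we may assume $|f|<1$. Then $a\,d\log f=(Ma/h)\,dh$ with $h^M=f$, and $|a|<|h|<1$ for $M$ large. The converse is clear.

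Let $W$ be the quotient of $\Omega_L$ by the forms of seminorm zero. Orthonormal bases of finite-dimensional subspaces define a norm on $\bigwedge^2W$. The formula
\[
d(a\,d\log f)=a\,d\log a\wedge d\log f
\]
shows that $d$ induces a map $W\to\bigwedge^2W$ of norm at most $1$.

Let $\wt W$ be the quotient of the closed unit ball of $W$ by the open one. The analogous reduction of $\bigwedge^2W$ is $\bigwedge^2\wt W$, so we get differentials $k\to\wt W\to\bigwedge^2\wt W$. We foliate the $B$-algebra $k$ by the kernel of $\Omega^1_k\to\wt W$. Thus $\Omega_k=k\,dk\subset\wt W$. Reductions are denoted by a tilde.

\subsection{A normal form}
The first lemma is a version of the classical splitting argument for irregular differential modules (compare \cite{KX10}).

\begin{lemma}\label{lem:irreducible}
Let $\nabla$ be an irreducible flat connection on $L^r$ with coefficients in $W$. In a suitable basis its matrix is $\theta\id+A$, with $d\theta=0$ and $\|A\|\leq1$.
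\end{lemma}

\begin{proof}
The trace of a flat matrix is closed, so we may twist $\nabla$ and assume that its trace is zero. In any other basis the trace is then of the form $d\log f$, and has norm at most $1$.

For $c\geq1$, call a seminorm $\mu$ on $L^r$ \emph{$c$-stable} if $\mu(\nabla_ve)\leq c\,\mu(e)$ for all $e$ and all linear forms $v$ on $W$ of norm at most $1$. A norm is $c$-stable if and only if the matrix $A$ of $\nabla$ in an orthonormal basis satisfies $\|A\|\leq c$.

Let $c$ be the infimum of the constants for which a stable norm exists. Take a minimizing sequence of norms, normalized to have maximum $1$ on the standard basis. Its pointwise limit along an ultrafilter is a nonzero $c$-stable seminorm. The kernel of this seminorm is a subconnection, hence is zero. So the infimum is attained.

Suppose that $c>1$. In a suitable basis we have $A=a\sum A_i\omega_i$, where $|a|=c$, the $\omega_i$ are orthonormal, and $A_i\in M_r(\cO)$. Since $\|A\wedge A\|=\|dA\|<c^2$, the matrices $\wt A_i$ commute. They have trace zero. A change of basis in $\mathrm{GL}_r(\cO)$ acts on them by conjugation, because its logarithmic derivative has norm at most $1$.

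If all the $\wt A_i$ are nilpotent, make them strictly upper triangular. Multiply the $j$th basis vector by $t^j$, with $|t|<1$ close to $1$. This makes $\|A\|<c$, a contradiction.

Otherwise one of them, say $\wt A_1$, has two distinct eigenvalues. We may assume that it is block diagonal, with two blocks having disjoint spectra. Choose $v$ of norm $1$ with $v(\omega_i)=\delta_{i1}$, and write $A_1=(M_{ij})$ in blocks. The graph of a matrix $X$ is stable under $\nabla_v$ if and only if
\[
M_{22}X-XM_{11}=-M_{21}+XM_{12}X-a^{-1}v(dX).
\]
The left-hand side is a bijective isometry of the space of matrices. The right-hand side is a strict contraction of the ball $|X|\leq|M_{21}|$, so there is a solution in this ball. After a change of basis congruent to $\id$ modulo $\gm$, the lower left block $C$ of $A$ therefore satisfies $v(C)=0$.

Flatness gives $dC+C\wedge A_{11}+A_{22}\wedge C=0$, where $A_{11}$ and $A_{22}$ are the diagonal blocks of $A$. Contracting with $v$ we obtain
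\[
v(A_{22})\,C-C\,v(A_{11})=-\iota_v\,dC.
\]
The left-hand side has norm $c\|C\|$ and the right-hand side has norm at most $\|C\|$. Hence $C=0$, which contradicts irreducibility.
\end{proof}

\begin{lemma}\label{lem:solvable}
Let $A\in M_r(W)$ be flat, with $\|A\|\leq1$. There is a filtration of $k^r$, stable under $d+\wt A$, such that the trace-free part of the connection matrix of each graded piece has entries in $\Omega_k$.
\end{lemma}

\begin{proof}
A linear form $v$ on $\wt W$ defines a derivation $v\circ d$ of $k$ and an operator $D_v=v\circ d+v(\wt A)$ on $k^r$. Define the linear form $[v,w]$ by
\[
[v,w](\omega)=v\bigl(d(w(\omega))\bigr)-w\bigl(d(v(\omega))\bigr)-d\omega(v,w).
\]
Flatness gives $[D_v,D_w]=D_{[v,w]}$. Let $\gk$ be the annihilator of $\Omega_k$. It satisfies $[v,\gk]\subset\gk$ for all $v$. Hence $\gs=\{D_w\mid w\in\gk\}$ is a Lie subalgebra of $M_r(k)$ which is normalized by all the $D_v$.

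We claim that $\gs$ is solvable. Choose $y_1,\dots,y_m\in L$ such that the entries of $A$ are linear combinations of the $dy_i$. Let $W_i$ be the span of $dy_1,\dots,dy_i$. Let $\gn_i\subset\gk$ be the annihilator of $\wt W_i$ and of the reductions of all the forms $d\log f$. These last forms are closed, so $[\gk,\gk]\subset\gn_0$.

Let $\omega\in W_i$ have norm at most $1$, and write $\omega\equiv a\,dy_i$ modulo $W_{i-1}$. Then
\[
d\omega=d\log a\wedge\omega+\xi,\qquad\xi\in W_{i-1}\wedge W,
\]
where the first term is omitted if $a=0$. We have $\|\xi\|\leq1$, and extending an orthonormal basis of $W_{i-1}$ shows that $\wt\xi\in\wt W_{i-1}\wedge\wt W$. Therefore $d\wt\omega$ vanishes on $\gn_{i-1}\times\gn_{i-1}$, that is, $[\gn_{i-1},\gn_{i-1}]\subset\gn_i$. Since $\gn_m$ acts by zero, the claim follows.

By Lie's theorem, $\gs$ has a nonzero weight space $E_\chi\subset k^r$. We check that it is stable under each $D=D_v$, by Lie's usual trace argument. Put $\delta=v\circ d$, let $0\neq e\in E_\chi$, and let $F$ be the span of $e,De,D^2e,\dots$. By induction on the exponent, each $x\in\gs$ is triangular on $F$ with diagonal entries $\chi(x)$. Since $\tr_F[D,x]=\delta(\tr_Fx)$, we get $\chi([D,x])=\delta(\chi(x))$. Thus
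\[
xDe=D(\chi(x)e)-[D,x]e=\chi(x)De.
\]
Repeating this on $k^r/E_\chi$, we obtain a stable filtration on whose graded pieces $\gs$ acts by scalars. The trace-free parts of the connection matrices of these pieces are annihilated by $\gk$, so their entries lie in $\Omega_k$.
\end{proof}

\begin{proposition}\label{prop:normal}
Every flat connection over $L$ has a basis, divided into blocks, in which its matrix is $\bigoplus_b(\theta_b\id+A_b)+C$, where
\begin{enumerate}
\item $A_b$ has entries in $\cO\,d\cO$, and $d+\wt A_b$ is a flat connection over $k$;
\item $\|C_{bb'}\|\cdot\max(1,\|\theta_b-\theta_{b'}\|)<1$ for all $b,b'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Forms of seminorm zero can be put into $C$, so we may work in $W$.

Suppose first that the connection is irreducible. Apply Lemmas \ref{lem:irreducible} and \ref{lem:solvable}, and lift a basis adapted to the filtration. The blocks below the diagonal then have norm less than $1$. Multiply the basis of the $b$th block by $t^b$, with $|t|<1$ close to $1$. Now all off-diagonal blocks have norm less than $1$, and the diagonal blocks have changed only by scalars. The trace-free part of a flat matrix is flat, and here $\|\theta_b-\theta_{b'}\|\leq1$. This gives (1) and (2).

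In general, choose such a basis on each factor of a Jordan--H\"older series, and multiply the $i$th one by $t^i$. As $|t|\to0$, the entries between different factors tend to zero, while the $\theta_b$ change by forms of norm at most $1$.
\end{proof}

\section{Frames of approximate eigenvectors}

\subsection{Good frames}
A \emph{valuation} of a field $K$ over $B$ will be a Krull valuation $|\cdot|_w$, possibly trivial, with $|B|_w\leq1$. Its ring is denoted by $\cO_w$.

\begin{lemma}\label{lem:cover}
For each valuation $w$ of $K$, let $\Sigma_w$ be a nonempty finite subset of $\cO_w\setminus\{0\}$. There are finitely many of these sets, $\Sigma_1,\dots,\Sigma_\mu$, with the following property. For each $u\in\prod\Sigma_i$ there is a polynomial $P_u$ over $B$, without constant term, such that $P_u(u_1^{-1},\dots,u_\mu^{-1})=1$.
\end{lemma}

\begin{proof}
The space of valuations is quasi-compact \cite[Chap.~VI, \S17]{ZS}, so we can choose the $\Sigma_i$ in such a way that every $\cO_w$ contains one of them. If the $u_i^{-1}$ generated a proper ideal of the subring $B[u_1^{-1},\dots,u_\mu^{-1}]$ of $K$, some valuation would satisfy $|u_i|_w>1$ for all $i$.
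\end{proof}

In the rest of this section, $R=B[x_1,\dots,x_\nu]$ is any foliated integral $B$-algebra of finite type. The map $B\to R$ need not be injective. Let $K$ be an algebraic closure of $\Frac R$, and let $R^+$ be the integral closure of $R$ in $K$. We fix a ring $R'$ between $R$ and $R^+$ \emph{whose residue fields at all prime ideals are algebraically closed}. For instance $R'=R^+$ will do.

For a valuation $w$ of $K$, put $D_w=\max(1,|x_1|_w,\dots,|x_\nu|_w)$. Each $f\in R'$ satisfies $|f|_w\leq D_w^m$ for some $m$ independent of $w$. Let $\cO'_w\subset\cO_w$ be the ring of fractions $f/h\in\cO_w$ with $f,h\in R'$ and $|h|_w\geq D_w^{-m}$ for some $m$. For $\gamma\in\Omega_K$ put
\[
\Gamma_w=\cO_w\,d\cO'_w\subset\Omega_K,\qquad
\Gamma_w(\gamma)=\{c\in\cO_w\mid c\gamma\in\Gamma_w\}\cdot\Gamma_w .
\]

\begin{definition}
Let $\nabla$ be a flat connection on $R^r$. A \emph{frame} is a finite family of pairs $(e_j,\alpha_j)\in K^r\times\Omega_K$ such that the $e_j$ span $K^r$. It is \emph{good at $w$} if, for all $j$,
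\[
\nabla e_j-\alpha_je_j\in\sum_l\Gamma_w(\alpha_j-\alpha_l)\,e_l .
\]
\end{definition}

Since $\cO_w$ is a valuation ring, this means that there are identities
\begin{equation}\label{eq:good}
\nabla e_j-\alpha_je_j=\sum_lc_{jl}\beta_{jl}\,e_l,\qquad c_{jl}(\alpha_j-\alpha_l)=\beta'_{jl},
\end{equation}
with $c_{jl}\in\cO_w$ and $\beta_{jl},\beta'_{jl}\in\Gamma_w$. The $e_j$ may be linearly dependent, and the $\alpha_j$ need not be closed. A union of frames which are good at $w$ is good at $w$. So is the \emph{multiple} $(fe_j,\alpha_j+d\log f)$ of such a frame by any $f\in K^\times$.

\begin{theorem}\label{th:frame}
Every flat connection on $R^r$ has a frame which is good at all valuations of $K$, whose vectors lie in $R'^{\,r}$ and include the standard basis.
\end{theorem}

\subsection{Proof of Theorem \ref{th:frame}}
For an integral $B$-algebra $S$, let $B_S$ be the image of $B$ in $S$, and put $\delta(S)=\dim B_S+\trdeg(S/B_S)$. We argue by induction on $\delta(R)$.

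\subsubsection*{First step: a compact space}
Let $\cX$ be the set of real multiplicative ultrametric seminorms on $R'$ with $|B|\leq1$ and $\max|x_i|=2$. It is compact for pointwise convergence. A valuation $w$ with $D_w>1$ defines a point $\sigma(w)\in\cX$ by
\[
|f|_{\sigma(w)}=\inf\{2^t\mid t\in\QQ,\ |f|_w\leq D_w^t\}.
\]

Fix $x\in\cX$. Let $\gp$ be its kernel and $\kappa$ the residue field of $R'_\gp$. Then $\kappa$ is algebraically closed and nontrivially valued. Let $k$ be the residue field of its valuation. By enlarging the value group and then taking a maximal immediate extension, we embed $\kappa$ in a field $L$ as in \S\ref{subsec:L} with the same residue field $k$. It is foliated as an $R$-algebra.

Let $\mathfrak q$ be the kernel of $B_R\to k$. Abhyankar's inequality \cite{Abhyankar56} and the dimension inequality \cite[Theorem 15.5]{Matsumura} give
\[
\dim_\QQ|\kappa^\times|+\trdeg(k/B_k)\leq\operatorname{ht}\mathfrak q+\trdeg(R/B_R).
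\]
Hence $\delta(k)<\delta(R)$. In particular $\cX$ is empty if $\delta(R)=0$.

\subsubsection*{Second step: a frame over $L$}
Apply Proposition \ref{prop:normal}. The space $\Omega^1_k$ has finite dimension. So the foliation of $k$ and the flat connections $d+\wt A_b$ are defined over a subalgebra of finite type of which $k$ is an algebraic closure. By induction, each block has a frame which is good at all valuations of $k$.

At each such valuation, the identities \eqref{eq:good} for all the blocks involve only finitely many elements of the valuation ring. Lemma \ref{lem:cover} gives sets $\Sigma_1,\dots,\Sigma_\mu\subset k^\times$ and polynomials $P_u$. For each $i$, the identities \eqref{eq:good} hold with $c_{jl}\in\CC[\Sigma_i]$ and $\beta_{jl},\beta'_{jl}\in\CC[\Sigma_i]\,d\CC[\Sigma_i]$.

Lift the $\Sigma_i$ to $\cO^\times$, and lift $c_{jl},\beta_{jl},\beta'_{jl}$ by the same polynomial expressions. Set them equal to zero for indices in different blocks. Lift the vectors of the frame of block $b$ to vectors $e_j$ in the $\cO$-lattice of that block, which they then generate. Lift its forms to $\cO\,d\cO$ and add $\theta_b$ to obtain $\alpha_j$.

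For each $i$, the first identity in \eqref{eq:good} now holds up to a term $\sum_l\omega_{jl}e_l$ with
\[
\|\omega_{jl}\|\cdot\max(1,\|\alpha_j-\alpha_l\|)<1,
\]
by Proposition \ref{prop:normal}. The second holds up to a form of norm less than $1$. By \eqref{eq:small}, we thus have for each $i$ identities
\begin{equation}\label{eq:certificate}
\begin{gathered}
\nabla e_j-\alpha_je_j=\sum_l(c_{jl}\beta_{jl}+t_{jl}\eta_{jl})\,e_l,\\
c_{jl}(\alpha_j-\alpha_l)=\beta'_{jl}+\eta'_{jl},\qquad t_{jl}(\alpha_j-\alpha_l)=\eta''_{jl},
\end{gathered}
\end{equation}
in which the $t_{jl}$ are nonzero and
\begin{equation}\label{eq:open}
t_{jl}\in\gm,\qquad\eta_{jl},\eta'_{jl},\eta''_{jl}\in\gm\,d\gm,\qquad1-P_u(u^{-1})\in\gm .
\end{equation}

\subsubsection*{Third step: descent to a neighbourhood of $x$}
These data are defined, and \eqref{eq:certificate} holds, over a $\kappa$-subalgebra $S\subset L$ of finite type. We may assume that the $t_{jl}$, the elements of the $\Sigma_i$ and one $r\times r$ minor of the $e_j$ are invertible in $S$. Conditions \eqref{eq:open} say that finitely many elements of $S$ have absolute value less than $1$.

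An algebraically closed, nontrivially valued field is existentially closed in every valued extension \cite{Robinson56}. Hence there is a $\kappa$-algebra homomorphism $S\to\kappa$ which preserves these inequalities. Applying it, we obtain \eqref{eq:certificate} and \eqref{eq:open} over $\kappa$.

Now lift the data to $R'_\gp$, and put $\gn=\{f\in R'_\gp\mid|f|_x<1\}$. The $e_j$ generate $(R'_\gp)^r$, and \eqref{eq:certificate} holds modulo the submodule generated by the forms $\pi\,df$ and $f\,d\pi$, with $\pi\in\gp R'_\gp$ and $f\in R'_\gp$. This submodule lies in $\gn\,d\gn$. Indeed, if $t\in\gn$ is a unit with $tf\in\gn$, then
\[
\pi\,df=\frac\pi t\,d(tf)-\frac{\pi f}t\,dt,\qquad f\,d\pi=tf\,d\Bigl(\frac\pi t\Bigr)+\frac{\pi f}t\,dt.
\]
As the $t_{jl}$ are units, we can absorb the errors into $\eta_{jl},\eta'_{jl},\eta''_{jl}$. So \eqref{eq:certificate} and \eqref{eq:open} hold over $R'_\gp$, with $\gn$ in place of $\gm$.

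All this takes place over $R'[1/s]$ for some $s\notin\gp$. Let $V$ be an open neighbourhood of $x$ in $\cX$ on which $|s|$ is bounded below and the inequalities \eqref{eq:open} persist.

Let $\sigma(w)\in V$. Then the same inequalities hold for $|\cdot|_w$, and $R'[1/s]\cap\cO_w\subset\cO'_w$. One of the sets $\Sigma_i$ lies in $\cO_w$: otherwise we could choose $u$ with $|u_i|_w>1$ for all $i$, and we would get $|1-P_u(u^{-1})|_w=1$. For this $i$, the identities \eqref{eq:certificate} show that $c_{jl}\beta_{jl}$ and $t_{jl}\eta_{jl}$ belong to $\Gamma_w(\alpha_j-\alpha_l)$. Thus \emph{the frame is good at every $w$ with $\sigma(w)\in V$}.

\subsubsection*{Fourth step: gluing}
Cover $\cX$ by finitely many such sets $V_a$, $a\geq1$, with frames $(e_{aj},\alpha_{aj})$ and denominators $s_a$. Let $\Omega'$ be the image of $\Omega_{R'}$ in $\Omega_K$. Replace $s_a$ by a power, and then multiply the frame by a high power of $s_a$. We obtain
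\begin{equation}\label{eq:clear}
e_{aj}\in R'^{\,r},\qquad s_a\alpha_{aj}\in\Omega',\qquad\varepsilon_{aj}:=\nabla e_{aj}-\alpha_{aj}e_{aj}\in s_a\Omega'^{\,r}.
\end{equation}
For $a=0$, take the standard basis with $\alpha_{0j}=0$, $s_0=1$ and $V_0=\varnothing$.

For a finite set $F\subset R'\setminus\{0\}$ without common zero on $\cX$, put $|F|=\max_{f\in F}|f|$. The functions $\frac1m\log(|F|/|G|)$ form a $\QQ$-vector space which is closed under maxima, contains the constant $\log2$, and separates the points of $\cX$. By the Stone--Weierstrass theorem it is dense in the space of continuous functions.

Choose continuous functions $\psi_a$ vanishing outside $V_a$, with $\max_a\psi_a\geq1$, and approximate them with a common $G$ and $m$. Raise the numerators to a common power, and multiply them by a power of the set of nonzero $x_i$. We obtain finite sets $F_a$ such that, with $F_0=\{1\}$,
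\begin{equation}\label{eq:weights}
2|F_a|\leq\max_b|F_b|\quad\text{on }\cX\setminus V_a,\qquad a\geq0.
\end{equation}

We claim that, for $N$ large, the union of the frames
\[
(f^Ne_{aj},\ \alpha_{aj}+N\,d\log f),\qquad a\geq0,\ f\in F_a,
\]
is good at every $w$. We must express each error $f^N\varepsilon_{aj}$ in the required form.

If $D_w=1$, then $R'\subset\cO'_w$ and $\Omega'\subset\Gamma_w$. By \eqref{eq:clear}, we can use the standard basis and the multiplier $c=fs_a$.

If $D_w>1$ and $\sigma(w)\in V_a$, the frame indexed by $(a,f)$ is good by itself.

Suppose finally that $D_w>1$ and $\sigma(w)\notin V_a$. Choose $h\in F_b$ of maximal absolute value at $\sigma(w)$, over all $b$. By \eqref{eq:weights},
\[
\sigma(w)\in V_b,\qquad|h|_w\geq1,\qquad|f/h|_w\leq D_w^{-1/2}.
\]
Let $t$ be one of the $x_i$ with $|t|_w=D_w$. For $y\in R'$ and $m$ large, $1/t$ and $y/t^m$ lie in $\cO'_w$, so $dy\in t^{m+1}\Gamma_w$. Also, $|s_b|_w$ is bounded below by a fixed power of $D_w$, and the $e_{bl}$ generate $R'[1/s_b]^r$. Hence there is an $m$, independent of $w$ and $N$, such that
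\[
f^N\varepsilon_{aj}\in(f/h)^Ns_at^m\sum_l\Gamma_w\,h^Ne_{bl},
\]
and such that $c=fs_at^{-m}$ satisfies
\[
c\in\cO_w,\qquad c\,(\alpha_{aj}+N\,d\log f-\alpha_{bl}-N\,d\log h)\in\Gamma_w .
\]
The quotient $(f/h)^Ns_at^m/c=(f/h)^{N-1}h^{-1}t^{2m}$ lies in $\cO_w$ as soon as $N>4m$. This proves the claim and the theorem.\hfill\qed

\section{Metrics of moderate growth}

\subsection{Curvature}
We return to the situation of \S\ref{subsec:reduction}. Let $H$ be a positive Hermitian matrix of class $C^2$ on $U$, and put $\langle s,s'\rangle=s'^*Hs$. The formal adjoint of $\nabla_j$ for this metric is
\[
\nabla_j^*=-\ov v_j-\ov{\operatorname{div}v_j}+G_j,\qquad G_j=H^{-1}A_j^*H-H^{-1}\ov v_j(H).
\]
Holomorphic operators commute with antiholomorphic ones, so
\[
\Theta_{ij}:=[\nabla_i,\nabla_j^*]=v_i(G_j)+[A_i,G_j]
\]
is a multiplication operator. Replacing $H$ by $He^{-\phi}$ adds $v_i\ov v_j\phi$ to $\Theta_{ij}$.

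\begin{theorem}\label{th:metric}
There are an integer $m_1$ and a metric $H$, with $H$ and $H^{-1}$ moderate, such that at every point of $U$
\begin{equation}\label{eq:nakano}
\sum_{i,j}\langle\Theta_{ij}u_j,u_i\rangle\geq\rho^{-2m_1}\sum_i|u_i|^2,\qquad u_1,\dots,u_p\in\CC^r.
\end{equation}
\end{theorem}

\begin{remark}
A scalar weight is not enough for this. For $H=\id$ we have $\Theta_{ij}=[A_i,A_j^*]$, which may have poles of any order. In general such a term is not dominated by the Levi form of a plurisubharmonic function of size $O(\log\rho)$.
\end{remark}

\subsection{Proof of Theorem \ref{th:metric}}

\subsubsection*{First step: the ring $R'$}
The derivations $\partial_a$ extend to $K$. Let $R'$ be the set of elements of $R^+$ whose derivatives of order at most $3$ lie in $R^+$. It is a ring containing $R$, and it is stable under the Galois group.

We check that its residue fields are algebraically closed. Let $\mathfrak P$ be a prime of $R^+$. Its residue field is algebraically closed; let $y$ be an element of it. After multiplying $y$ by an element of $R\setminus\mathfrak P$, we can lift its minimal polynomial to a monic $F\in R[X]$, and $y$ to a root $\vartheta\in R^+$ of $F$. Then $s=F'(\vartheta)\notin\mathfrak P$, and $s\partial_a$ preserves $R[\vartheta]$. It follows that $s^6$ and $s^6\vartheta$ lie in $R'$. So $y$ belongs to the residue field of $\mathfrak P\cap R'$.

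Apply Theorem \ref{th:frame} to the dual connection, and adjoin to the frame all its Galois conjugates. The $e_j$ are then multivalued linear forms on $\CC^r$, and
\[
|s|^2=\sum_j|e_j(s)|^2
\]
defines a single-valued metric $H_0\geq\id$ outside a hypersurface.

\subsubsection*{Second step: a weight}
For each valuation $w$, write the forms $\beta_{jl},\beta'_{jl}$ of \eqref{eq:good} as sums of terms $y\,d(f/h)$, with $y\in\cO_w$ and $f/h\in\cO'_w$. Let $\Sigma_w$ consist of $1$ and of the nonzero elements among the $c_{jl}$, the $y$, the $f/h$ and the $1/(ht^m)$. Here $t\in\{1,x_1,\dots,x_\nu\}$ satisfies $|t|_w=D_w$, and $m$ is large enough for $1/(ht^m)$ to lie in $\cO_w$.

Apply Lemma \ref{lem:cover}. Outside a hypersurface, all the data are holomorphic on a finite unramified covering. The elements of $B$ are bounded on $U$. The identities $P_u(u^{-1})=1$ therefore give a constant $C$ such that, at each point of this covering, all the elements of at least one $\Sigma_i$ are bounded by $C$.

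Put
\[
\phi_0=\sum\log\bigl(1+\rho^M(|f|^2+|h|^2)\bigr),
\]
where $M$ is large and the sum runs over the pairs $(f,h)$ used in $\Sigma_1,\dots,\Sigma_\mu$ and over their conjugates. Each term is plurisubharmonic. Where $\Sigma_i$ is bounded by $C$, its pairs satisfy $\rho^M|h|^2\geq C^{-2}$. The Levi form of the corresponding term is then bounded below by a constant times that of $\log(|f|^2+|h|^2)$, hence by a constant times $|d(f/h)|^2$.

Let $v=\sum\xi_iv_i$ with $0\neq\xi\in\CC^p$. Write $\alpha_j$ for $\alpha_j(v)$ and put $\varepsilon_j=\nabla_ve_j-\alpha_je_j$. By \eqref{eq:good}, at each point of the covering there are numbers $b_{jl}$ with
\begin{equation}\label{eq:pointwise}
\varepsilon_j=\sum_lb_{jl}e_l,\qquad|b_{jl}|^2+|b_{jl}|\,|\alpha_j-\alpha_l|\leq C'\,v\ov v\phi_0 .
\end{equation}

\subsubsection*{Third step: the curvature of $H_0$}
Put $\Theta_v=\sum\xi_i\ov\xi_j\Theta_{ij}$, which is self-adjoint, and $D=\ov v-\sum\ov\xi_jG_j$. If $s$ is smooth and $\nabla_vs=0$, then
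\[
v\ov v|s|^2=|Ds|^2-\langle\Theta_vs,s\rangle .
\]
Multiplying a holomorphic flat basis by antiholomorphic functions, we can find such an $s$ with a prescribed value at a given point and with $Ds=0$ there.

Put $s_j=e_j(s)$ and $\tau_j=\ov vs_j+\ov\alpha_js_j$. We have $vs_j=\alpha_js_j+\varepsilon_j(s)$, and $\alpha_j$ and $\varepsilon_j$ are holomorphic. Expanding, we find
\[
v\ov v|s_j|^2=|\tau_j|^2+|\varepsilon_j(s)|^2+2\operatorname{Re}\bigl(\ov s_j\,\varepsilon_j(\ov vs+\ov\alpha_js)\bigr).
\]
At the given point,
\[
\varepsilon_j(\ov vs+\ov\alpha_js)=\sum_lb_{jl}\bigl(\tau_l+(\ov\alpha_j-\ov\alpha_l)s_l\bigr).
\]
Sum over $j$, use \eqref{eq:pointwise}, and absorb the terms containing $\tau_l$ into $\sum|\tau_j|^2$. This gives $v\ov v|s|^2\geq-C''(v\ov v\phi_0)|s|^2$, that is,
\[
\Theta_v\leq C''\,v\ov v\phi_0 .
\]

On the other hand $\tr\Theta_v=-v\ov v\log\det H_0$, and $\log\det H_0$ is plurisubharmonic by the Cauchy--Binet formula. This bounds the eigenvalues of $\Theta_v$ from below. We get
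\[
\|\Theta_v\|\leq v\ov v\phi,\qquad\phi=rC''\phi_0+\log\det H_0+\log\rho=O(\log\rho).
\]
At a given point, change the basis $v_i$ linearly so that $v_i\ov v_j\phi=\delta_{ij}$. Polarization gives $\|\Theta_{ij}\|\leq2$ in this basis. So the curvature form of $H_1=H_0e^{-(2p+1)\phi}$ is at least $\sum(v_i\ov v_j\phi)\langle u_j,u_i\rangle$. Thus $H_1$ satisfies \eqref{eq:nakano} outside a hypersurface.

\subsubsection*{Fourth step: smoothing}
By the choice of $R'$, the derivatives of $H_1^{\pm1}$ of order at most $3$ are bounded by a power of $\rho$ outside a hypersurface. Hence $H_1$ extends to a $C^2$ metric on $U$ whose second derivatives have local Lipschitz constants bounded by a power of $\rho$. By continuity, \eqref{eq:nakano} holds on all of $U$.

Let $H(x)$ be the average of $H_1(x+\rho(x)^{-M}\zeta)$ against a smooth probability measure in $\zeta$ with small support. Then $H^{\pm1}$ is moderate. The derivatives of $H-H_1$ of order at most $2$ are bounded by $M^2\rho^{m-M}$, with $m$ independent of $M$. For $M$ large, $H$ satisfies \eqref{eq:nakano} with a larger $m_1$.\hfill\qed

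\section{Solving the equation in distributions}

We conjugate by the moderate matrix $H^{1/2}$. From now on $\nabla_i=v_i+A_i$ with $A_i$ moderate, adjoints are taken in the unweighted space $L^2(U)$, and \eqref{eq:nakano} holds.

The complex is not elliptic across the leaves, so an $L^2$ estimate alone does not cover all distributions. We will conjugate it by an elliptic operator whose symbol has a plurisubharmonic logarithm on the cotangent bundle.

\subsection{An operator calculus}
We consider functions on $U$ depending on a large integer $N$ and on a parameter $\lambda\geq1$. All bounds are uniform in $\lambda$. Call $a$ \emph{admissible} if for each $\gamma$ there is an $m$ with $|\partial^\gamma a|\leq(N\rho)^m$. Call it \emph{negligible} if, for all $\gamma$ and $m$, we have $|\partial^\gamma a|\leq(N\rho)^{-m}$ once $N$ is large. Put
\[
\hbar=\rho^{-N},\qquad Y_a=\hbar\,\partial_a,\qquad P=1+\sum_{a=1}^nY_a^*Y_a .
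\]
The function $\hbar$ is negligible, and the first derivatives of $\log\hbar$ are admissible.

For integers $s\geq0$ and $l$, let $H^{s,l}$ be the space of $u$ such that $\rho^l\hbar^{|\gamma|}\partial^\gamma u\in L^2$ for $|\gamma|\leq s$. Let $H^{-s,-l}$ be its dual. The intersection of these spaces is $\cS(U)$ and their union is $\cS'(U)$.

\begin{lemma}\label{lem:P}
For $N$ large, $P:H^{s+2,l}\to H^{s,l}$ is bijective for all $s,l\in\ZZ$. For fixed $s$ and $l$, the norm of its inverse stays bounded as $N\to\infty$.
\end{lemma}

\begin{proof}
Integration by parts shows that $P$ is uniformly coercive on $H^{1,0}$. Its conjugate by $(\mu+\rho)^l$, for a constant $\mu\geq0$, is still uniformly coercive when $|l|\sup|\hbar\,d\rho|/(\mu+2)$ is small. For fixed $l$ this holds with $\mu=0$ and $N$ large. For fixed large $N$ it holds for any $l$ with $\mu$ large. The Lax--Milgram lemma now gives the case $s=-1$.

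On balls of radius $\hbar(x)$, rescaled to unit size, $P$ is uniformly elliptic with uniformly smooth coefficients. The interior estimates on these balls give the cases $s\geq0$, and duality gives the others.
\end{proof}

Give degree $0$ to admissible functions, degree $1$ to $Y_a$ and $Y_a^*$, and degree $-2$ to $P^{-1}$. Let $\Psi^d$ be the set of finite sums of products of these generators of total degree at most $d$. Let $\cJ^d\subset\Psi^d$ be the set of such sums in which each product has a negligible factor.

By Lemma \ref{lem:P}, for each $T\in\Psi^0$ there is an $m$ such that $\rho^{-m}T$ is bounded on $L^2$ for all large $N$. A negligible factor gains any fixed power of $N\rho$, so
\begin{equation}\label{eq:negligible}
\lim_{N\to\infty}\|\rho^mT\rho^m\|_{L^2\to L^2}=0\qquad\text{for all $T\in\cJ^0$ and all $m$}.
\end{equation}

We have $[\Psi^d,\Psi^{d'}]\subset\cJ^{d+d'}$. This is immediate for functions and for $Y_a,Y_a^*$, and it extends to $P^{-1}$ because $[P^{-1},T]=-P^{-1}[P,T]P^{-1}$. Write $v_i=\sum_bv_{ib}\partial_b$. Then
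\[
[v_i,Y_a]=(v_i\log\hbar)Y_a-\sum_b(\partial_av_{ib})Y_b,\qquad[v_i,Y_a^*]\equiv(v_i\log\hbar)Y_a^*\mod\cJ^0 .
\]
So commutation with $v_i$ preserves each $\Psi^d$ and each $\cJ^d$. The same holds for $\ov v_i$.

On $U\times\CC^n$, with fibre coordinates $\xi$, put $y_a=\hbar\xi_a$ and $\varpi=1+|y|^2$. Let $\cR$ be the ring of functions $F(y,\ov y)/\varpi^m$, where $F$ is a polynomial of degree at most $2m$ with admissible coefficients. The substitution $y_a\mapsto Y_a$, $\ov y_a\mapsto Y_a^*$, $\varpi^{-1}\mapsto P^{-1}$ defines a ring homomorphism
\[
\Op:\cR\longrightarrow\Psi^0/\cJ^0
\]
which takes complex conjugates to adjoints. By the formulas above, commutation with $v_i$ corresponds to the holomorphic vector field
\[
V_i=v_i-\sum_{a,b}(\partial_av_{ib})\,\xi_b\,\frac{\partial}{\partial\xi_a},
\]
and commutation with $\ov v_i$ corresponds to $\ov V_i$.

Fix an integer $\ell\geq1$ and a real admissible function $\chi$. Put
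\[
Q=\hbar^{-2\ell}P^\ell,\qquad L_i=Q^{-1}(\nabla_i+v_i\chi)\,Q,\qquad\sigma=\hbar^{-2}+|\xi|^2=\hbar^{-2}\varpi .
\]
The $L_i$ commute. Let $b_i\in\Psi^0$ be a representative of $\Op(\ell\,V_i\log\sigma)$. It does not depend on $\chi$, and the rules above give
\begin{equation}\label{eq:Li}
L_i\equiv\nabla_i+v_i\chi+b_i\mod\cJ^0 .
\end{equation}

\begin{lemma}\label{lem:positive}
For $N$ large and $u_1,\dots,u_p\in\cS(U)^r$,
\[
\sum_{i,j}\bigl([L_i,L_j^*]u_j,u_i\bigr)_{L^2}\geq\frac12\sum_i\|\rho^{-m_1}u_i\|^2+2\int\sum_{i,j}(v_i\ov v_j\chi)\langle u_j,u_i\rangle .
\]
\end{lemma}

\begin{proof}
The $b_i$ are scalar operators, so \eqref{eq:Li} gives
\[
[L_i,L_j^*]\equiv\Theta_{ij}+2v_i\ov v_j\chi+2\ell\Op(V_i\ov V_j\log\sigma)\mod\cJ^0 .
\]
Put $\psi=\log\hbar^{-2}$, which is plurisubharmonic. Put $y_0=1$, $\mu_{i0}=v_i\psi$, and $\mu_{ia}=\hbar\,V_i\xi_a$ for $a\geq1$. Lagrange's identity gives
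\[
V_i\ov V_j\log\sigma=\sum_{a\geq0}\frac{y_a}\varpi\,(v_i\ov v_j\psi)\,\frac{\ov y_a}\varpi+\sum_{0\leq a<b}w_{iab}\ov{w_{jab}},\qquad w_{iab}=\frac{\mu_{ia}y_b-\mu_{ib}y_a}\varpi .
\]
The functions $y_a/\varpi$ and $w_{iab}$ lie in $\cR$. Hence $\Op(V_i\ov V_j\log\sigma)$ is represented by a sum of operator matrices of the forms $T(v_i\ov v_j\psi)T^*$ and $T_iT_j^*$. These are nonnegative. The lemma follows from \eqref{eq:nakano} and \eqref{eq:negligible}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Let $f$ be a closed element of degree $q\geq1$. Choose $\ell\geq1$ such that
\[
|f(\varphi)|\leq C\sum_{|\gamma|\leq\ell}\|\rho^\ell\partial^\gamma\varphi\|.
\]
The fields $v_i$ need not be complete. We deal with this by the auxiliary weights of H\"ormander \cite[\S\S4.1--4.4]{Hormander}.

\subsubsection*{First step: the auxiliary weights}
Choose $m_2$ so that $\rho^{-m_2}b_i$, $\rho^{-m_2}b_i^*$ and $\rho^{-m_2}v_i(\log\rho)$ are bounded on $L^2$ for all large $N$. Put $\theta=\theta_0(\rho/\lambda)$, where $0<\theta_0\leq1$ is smooth, $\theta_0(t)=1$ for $t\leq2$, and $\theta_0(t)=t^{-m_2}$ for $t\geq3$.

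Put $\chi=\lambda^M\chi_0(\rho/\lambda)$, where $\chi_0$ is smooth and convex, $\chi_0(t)=0$ for $t\leq1$, and $\chi_0'(t)=t^{M-1}$ for $t\geq2$. Then $\chi\geq0$ is plurisubharmonic. We fix $M$, independent of $\lambda$, so large that
\begin{equation}\label{eq:chi}
(v_i\ov v_j\chi)_{i,j}\geq\Bigl(\theta^{-2}+3\sum_i|v_i\log\theta|^2\Bigr)\id\qquad\text{where }\rho\geq2\lambda .
\end{equation}
The functions $\theta^{\pm1}$, $\chi$ and $e^{-\chi}$ are admissible.

\subsubsection*{Second step: the estimate}
Let $L=\sum_{i\leq p}dz_i\wedge L_i$, so that $L^2=0$. Let $\iota_i$ be the adjoint of $dz_i\wedge$. For a $q$-form $u'$ with coefficients in $\cS(U)^r$ we have
\[
\|Lu'\|^2+\|L^*u'\|^2=\sum_i\|L_iu'\|^2+\sum_{i,j}\bigl([L_i,L_j^*]\iota_ju',\iota_iu'\bigr)_{L^2},
\]
and $\sum|\iota_iu'|^2=q|u'|^2$. Take $u'=\theta u$. Modulo $\cJ^0$ we have $\theta L_i\theta^{-1}\equiv L_i-v_i\log\theta$ and $\theta L_i^*\theta^{-1}\equiv L_i^*+\ov v_i\log\theta$. By \eqref{eq:negligible}, as $N\to\infty$, the left-hand side is at most
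\[
3\|\theta Lu\|^2+3\|\theta L^*u\|^2+6\sum_i\|(v_i\log\theta)u'\|^2+o(1)\,\|\rho^{-m_1}u'\|^2 .
\]
By Lemma \ref{lem:positive} and \eqref{eq:chi}, we can fix $N$ so that, for all $\lambda$,
\begin{equation}\label{eq:estimate}
\|\rho^{-m_1}u\|^2\leq12\bigl(\|\theta Lu\|^2+\|\theta L^*u\|^2\bigr).
\end{equation}
We also take $N$ so large that $\hbar^{2\ell}e^{-\chi}f$ is bounded in $H^{-\ell,m_1}$, uniformly in $\lambda$.

The estimate extends to every $u\in L^2$ such that $\theta Lu$ and $\theta L^*u$ lie in $L^2$. Indeed, fix $\lambda$. By \eqref{eq:Li}, each of $\theta L$ and $\theta L^*$ is a first order differential operator plus a bounded operator. The commutators of the differential parts with cut-off functions of $\rho/\mu$ are uniformly bounded, and their supports go to infinity with $\mu$. So cutting off and applying Friedrichs' lemma approximates $u$ by test forms in the graph norm.

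\subsubsection*{Third step: the solution}
Let $T=L\theta$ in degree $q-1$ and $T'=\theta L$ in degree $q$, both with their maximal domains in $L^2$. Then $T'T=0$. The form $f_\lambda=Q^{-1}(e^{-\chi}f)$ lies in $\ker T'$. By Lemma \ref{lem:P}, $\|\rho^{m_1}f_\lambda\|$ is bounded independently of $\lambda$.

Let $u$ be in the domain of $T^*$, and let $u_1$ be its orthogonal projection to $\ker T'$. Then $T^*u_1=T^*u$, and \eqref{eq:estimate} gives
\[
|(f_\lambda,u)|=|(f_\lambda,u_1)|\leq C\|T^*u\|.
\]
Hence $f_\lambda=Tg_\lambda$ with $\|g_\lambda\|\leq C$. The tempered form $u_\lambda=Q(\theta g_\lambda)$ satisfies $\nabla u_\lambda=f$ on $\{\rho<\lambda\}$, since $\chi$ vanishes there.

The operator $Q$ does not depend on $\lambda$. If $g_\infty$ is a weak limit of $\theta g_\lambda$ in $L^2$ as $\lambda\to\infty$, then $Qg_\infty$ is tempered and $\nabla(Qg_\infty)=f$.\hfill\qed

\section{Consequences}

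\subsection{Test functions and the Cauchy problem}
We keep the assumptions of \S\ref{subsec:reduction}, with the original holomorphic operators $\nabla_i$.

\begin{corollary}\label{cor:closed}
The complex \eqref{eq:complex} with $\cS(U)$ in place of $\cS'(U)$ is exact in degrees $q<p$, and its last differential has closed range.
\end{corollary}

\begin{proof}
Up to sign, the transposes of the $\nabla_i$ are the commuting operators $v_i+\operatorname{div}v_i-{}^tA_i$. Theorem \ref{th:main} applies to them. So the dual of our complex of Fr\'echet spaces has weakly closed ranges and is exact except at one end. The closed range theorem gives the result.
\end{proof}

For $a\in\CC^p$, the submanifold $U_a=\{z_1=a_1,\dots,z_p=a_p\}$ is transverse to the leaves. In a flow box with a flat basis, a solution of $\nabla s=0$ is an antiholomorphic function of $z_1,\dots,z_p$ with values in transverse distributions. It therefore has a restriction to $U_a$.

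\begin{corollary}\label{cor:cauchy}
Every compactly supported $\CC^r$-valued distribution on $U_a$ is the restriction of a tempered solution of $\nabla s=0$ on $U$.
\end{corollary}

\begin{proof}
We may assume that the support lies in a flow box. Extend the datum to a local solution, and multiply it by a cut-off function of $z_1,\dots,z_p$ equal to $1$ near $a$. We get a compactly supported $s_0$ such that $\nabla s_0$ vanishes near $U_a$.

Let $\delta$ be the differential of the Koszul complex of $\ov z_1-\ov a_1,\dots,\ov z_p-\ov a_p$, placed in degrees $\leq0$. Form the total complex with differential $\nabla+\delta$. It is exact on compactly supported distributions on $U\setminus U_a$. So $s_0-F$ is closed for some $F$ with compact support in $U\setminus U_a$.

By Theorem \ref{th:main}, the tempered total complex is quasi-isomorphic to the Koszul complex of the space of tempered solutions. Thus $s_0-F$ is cohomologous to a tempered solution $s$. The same quasi-isomorphism holds for germs, by Corollary \ref{cor:ext} with $Z$ empty. Near each point of $U_a$ we therefore have $s_0-s=\sum(\ov z_i-\ov a_i)s_i$, with local solutions $s_i$. Hence $s$ and $s_0$ have the same restriction.
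\end{proof}

\begin{corollary}
In the situation of Corollary \ref{cor:ext}, the pairing
\[
\cM\otimes_\CC\cHom_{\cD_X}(\cM,\Dbmz_X)\longrightarrow\Dbmz_X
\]
has zero kernel on both sides.
\end{corollary}

\begin{proof}
Only the kernel in $\cM$ needs an argument. Represent a nonzero germ of $\cM$ on a small ball, and pass to an open set $U_f$ as in \S\ref{subsec:reduction}. There the germ acts on solutions as a nonzero differential operator in $\partial_{p+1},\dots,\partial_n$. These fields are tangent to the $U_a$. By Corollary \ref{cor:cauchy}, some tempered solution $s$ on $U_f$ is not annihilated. For $M$ large, $\ov f{}^Ms$ extends to a tempered solution on $U$, which is not annihilated either.
\end{proof}

\subsection{Relation with earlier results}
When $\cF$ is the whole tangent sheaf, Corollary \ref{cor:ext} is the vanishing statement for meromorphic connections in \cite{Kashiwara86,Sabbah00,Mochizuki11a,Sabbah13}. Those works also prove that the Hermitian dual is holonomic, which we do not reprove. The use of spaces of valuations to study flat connections in several variables is due to Kedlaya \cite{Kedlaya}. We ask for less than a good formal structure. Since a frame may be redundant, frames found near different valuations can be glued without being compatible with each other.

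For the foliation by the fibres of a projection, T.~Monteiro Fernandes and Sabbah \cite{MFS} construct a Hermitian duality for relative regular holonomic modules. They use distributions which are holomorphic in the parameter, so their result and ours do not contain each other.

The $\ov\partial$-equation along leaves has been studied with $L^2$ methods by B.~Berndtsson and N.~Sibony \cite{BS02} and by J.~E.~Forn\ae ss and E.~F.~Wold \cite{FW}. Q.~Ji and J.~Yao prove that the leafwise $L^2_{\rm loc}$ cohomology vanishes when there is an exhaustion which is strictly plurisubharmonic along the leaves \cite{JY25}. They also show that global solvability can fail for foliations with Stein leaves \cite{JY26}. The additional difficulty in Theorem \ref{th:main} is to keep moderate growth in the presence of irregular singularities, and this is the role of Theorem \ref{th:frame}.

\begin{remark}
Corollary \ref{cor:closed} applies, for instance, to any flat connection with Laurent polynomial coefficients along a linear foliation of $(\CC^*)^n$, whatever its slopes. The real analogue is false already in rank one: a constant vector field of Liouville slope on a compact torus does not have closed range on smooth functions.
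\end{remark}

\end{document}
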